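\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\ket}[1]{\lvert #1\rangle}
\newcommand{\bra}[1]{\langle #1\rvert}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\class}[1]{\textup{#1}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}

\title{\bf Quantum interactive proofs with a relative gap are in PSPACE}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the maximum acceptance probability of a quantum interactive proof system, with any polynomial number of messages, can be approximated in polynomial space to within a factor $1+1/\mathit{poly}$, however small that probability is. The proof gives a parallel algorithm, based on operator scaling, whose number of iterations depends on no width or condition number. It also places relative-error approximation of the diamond norm in $\class{NC}$.
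\end{abstract}

\section{Introduction}

The theorem $\class{IP}=\class{PSPACE}$ \cite{LFKN92,Sha92} has an easy half: a classical interactive proof system is a game tree, and its value can be computed exactly in polynomial space. For quantum proof systems this half is the difficult one. Their value is the optimum of an exponentially large semidefinite program, which gives only $\class{QIP}\subseteq\class{EXP}$ \cite{KW00}. Jain, Upadhyay and Watrous \cite{JUW09} showed that a parallel algorithm for the two-message program yields $\class{QIP}(2)\subseteq\class{PSPACE}$. Their method was extended to prove $\class{QIP}=\class{PSPACE}$ \cite{JJUW11}, and was then simplified and generalized \cite{Wu10,GW13}. Liu \cite{Liu26} recently proved that $\class{QIP}(2)=\class{PSPACE}$ as well.

All of these simulations need an inverse-polynomial \emph{additive} gap. They cannot tell a proof system of value $2^{-n}$ from one of value $2^{-2n}$. Yet that is the range in which one asks how many bits of security a protocol has, how much conditional min-entropy a state has, or how close two nearly identical circuits are. Exact evaluation is not an available substitute, because quantum interactive proofs with doubly exponentially small gaps capture $\class{EXP}$ \cite{IKW12}.

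This paper shows that a \emph{relative} gap is enough. Write $\omega(V,x)$ for the maximum probability with which a verifier $V$ can be made to accept $x$.

\begin{theorem}\label{thm:pspace}
Let $V$ be a quantum verifier that exchanges polynomially many messages, and let $k$ be a polynomial. There is a polynomial-space algorithm that, on input $x$, outputs a rational number $w$ with
\[
\omega(V,x)\le w\le\Bigl(1+\frac{1}{k(\abs{x})}\Bigr)\,\omega(V,x).
\]
Consequently, quantum interactive proof systems whose completeness and soundness have ratio at least $1+1/\mathit{poly}$ capture exactly $\class{PSPACE}$.
\end{theorem}

To our knowledge, the best upper bound previously known for this problem was $\class{EXP}$, even for two messages. Theorem~\ref{thm:pspace} contains $\class{QIP}=\class{PSPACE}$ as a special case, and it does not follow from that result by black-box amplification (Section~\ref{sec:blackbox}).

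The theorem comes from a parallel algorithm for explicitly given instances (Theorem~\ref{thm:main}). For two messages, the algorithm solves the semidefinite program of \cite{JUW09} to relative error for \emph{every} positive semidefinite objective. The algorithm of \cite{JUW09} has depth polynomial in the condition number of the objective, and needs a lossy conditioning step for that reason. Parallel algorithms free of such a dependence are called width-independent. They are known for positive linear programs \cite{LN93} and for packing semidefinite programs \cite{JY11,PTZ16,ALO16}. The program of \cite{JUW09} is instead of covering type. An algorithm for general covering programs was proposed in \cite{JLL20}, but its authors later reported an error in the iteration bound; see also \cite{Ovs26}. We treat only the programs that come from interactions, and we use their structure.

The idea is as follows. Between two of its actions, the verifier's private memory is untouched. We may therefore insert an invertible operator $g$ on that memory at the end of one action, and $g^{-1}$ at the start of the next, without changing the value. The product of the norms of the rescaled actions is an upper bound on the square root of the value. We lower a smooth version of this product by steepest descent in the spectral norm. When no further progress is possible, the states favored by consecutive actions nearly agree on the verifier's memory. Uhlmann's theorem then supplies a prover who nearly attains the bound. The proof needs neither semidefinite programming duality nor a reduction to three messages.

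Several ingredients have earlier sources. The formula for the value as an infimum over rescalings is a form of the known dual programs \cite{KW00,GW07,Wat09}. It is also familiar from the diamond norm \cite{Kit97} and from completely bounded multilinear maps \cite{CS87}. Minimizing a norm over a group action, with a mismatch of marginals as the gradient, is the approach of operator scaling \cite{Gur04,GGOW20,BFG19}. Steepest descent in an $\ell_\infty$-type norm is familiar from flow algorithms \cite{She13,KLOS14}. Our initial rescaling is a canonical form for matrix product states \cite{PVWC07}, and our rational substitute for the sign function is in the spirit of \cite{New64}. What is new is the resulting width-independent parallel algorithm and its consequences.

The result concerns small acceptance probabilities, and it changes no bounded-error class. In particular, we do not settle whether $\class{QSZK}$, $\class{QRG}(1)$, or $\oplus\class{MIP}^*$ with a constant gap equals $\class{PSPACE}$.

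Section~\ref{sec:prelim} fixes notation, and Section~\ref{sec:qip} defines the proof systems. Section~\ref{sec:chains} formulates the scaling problem and states the main theorem. Section~\ref{sec:overview} outlines the algorithm, Sections~\ref{sec:prepare} and~\ref{sec:descent} analyze its two parts, and Section~\ref{sec:precision} accounts for precision and depth. Section~\ref{sec:further} gives further consequences, and Section~\ref{sec:conclusion} concludes.

\section{Preliminaries}\label{sec:prelim}

\subsection{Linear algebra notation and terminology}

All spaces are finite-dimensional complex Euclidean spaces. We write $\ip{A}{B}=\tr(A^*B)$, and $A\le B$ means that $B-A$ is positive semidefinite. The Schatten $p$-norm is $\norm{A}_p$, and the spectral norm is $\norm{A}$. We abbreviate $(g^{-1})^*$ as $g^{-*}$. An operator on one tensor factor is understood to act as the identity on the others.

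Two standard facts are used. The first is H\"older's inequality for Schatten norms \cite{Bha97}. If a product consists of $2q$ factors equal to $K$ or $K^*$, interspersed with operators $E_1,\ldots,E_m$, then its trace has absolute value at most $\norm{K}_{2q}^{2q}\prod_i\norm{E_i}$.

The second combines Uhlmann's theorem \cite{Uhl76} with the fidelity bound $\mathrm{F}(\rho,\sigma)\ge1-\frac12\norm{\rho-\sigma}_1$ \cite{FvdG99}. Suppose that $\psi\in\A\otimes\V$ and $\phi\in\B\otimes\V$ purify density operators $\sigma$ and $\rho$ on $\V$, and that $\dim\B\ge\dim\A$. Then some isometry $U:\A\to\B$ satisfies
\begin{equation}\label{eq:uhlmann}
\norm{U\psi-\phi}^2\le\norm{\sigma-\rho}_1 .
\end{equation}

\subsection{Remarks on parallel computation}

Input matrices have entries with rational real and imaginary parts, written in binary. Sums, products, powers with polynomially bounded exponents, and inverses of such matrices can be computed exactly in $\class{NC}$. The same holds for comparison and rounding of rational numbers \cite{Csa76,BCP83,Gat93}. Our algorithm uses only these operations. We also use the fact that polynomial-space uniform circuits of polynomial depth can be evaluated in polynomial space \cite{Bor77}. As usual, an output tape is not counted toward a space bound.

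\section{Quantum interactive proof systems with a relative gap}\label{sec:qip}

\subsection{Definition}

On input $x$, a verifier is described by polynomial-time generated unitary circuits $V_0,\ldots,V_r$, where $r\ge1$ is polynomially bounded. The circuits act on a message register and a private register. As in \cite{JUW09}, their gates come from a finite universal set whose entries have rational real and imaginary parts.

Both registers start in the all-zero state. Between consecutive circuits, the prover applies an arbitrary operation to the message register and its own memory. By purification, we may take each such operation to be an isometry. At the end, the verifier measures one qubit, and $\Pi$ denotes the projection onto acceptance. Protocols in which the prover speaks first are included by taking $V_0=I$.

A promise problem has a \emph{proof system with a relative gap} if there are a verifier $V$, a polynomial $k$, and a polynomial-time computable rational function $s(x)>0$ such that:
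\begin{enumerate}
\item (Completeness) On yes-instances, $\omega(V,x)\ge(1+1/k(\abs{x}))\,s(x)$.
\item (Soundness) On no-instances, $\omega(V,x)\le s(x)$.
\end{enumerate}
The threshold $s(x)$ may be exponentially small. Every bounded-error proof system has a relative gap, so every problem in $\class{PSPACE}$ has such a system.

\subsection{Black-box amplification is impossible}\label{sec:blackbox}

Suppose that an oracle $f:\{0,1\}^n\to\{0,1\}$ takes the value 1 either $2^{n-1}+1$ times (yes) or $2^{n-1}$ times (no). The one-query Deutsch--Jozsa circuit produces the all-zero outcome with probability $4^{1-n}$ in the first case and 0 in the second. This is a relative gap, obtained with no prover at all.

Now consider a bounded-error verifier that makes $t$ queries, and fix a yes-instance together with its honest prover. Some point with $f=1$ has total query weight at most $t/2^{n-1}$. Changing $f$ there gives a no-instance. By the hybrid argument \cite{BBBV97}, the same prover's success probability changes by $O(t2^{-n/2})$. Hence $t=\Omega(2^{n/2})$, so a relative gap cannot be converted efficiently to bounded error in a black-box manner.

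\section{Maximum acceptance probability as a scaling problem}\label{sec:chains}

A \emph{chain} with $r\ge1$ turns is a sequence $K=(K_0,\ldots,K_r)$ of arbitrary linear operators
\[
K_j:\Y_j\otimes\V_j\to\X_{j+1}\otimes\V_{j+1},
\qquad\text{where}\quad \Y_0=\V_0=\V_{r+1}=\C .
\]
For $1\le j\le r$, the spaces $\X_j$, $\Y_j$ and $\V_j$ represent the question, the answer and the verifier's memory in turn $j$. Throughout, $D\ge2$ is an upper bound on the dimensions of the domain and codomain of every $K_j$.

A \emph{prover} consists of spaces $\W_0=\C,\W_1,\ldots,\W_r$ and isometries $U_j:\W_{j-1}\otimes\X_j\to\W_j\otimes\Y_j$. The \emph{value} of the chain is
\[
\nu(K)=\sup\,\norm{K_rU_rK_{r-1}\cdots K_1U_1K_0},
\]
where the supremum is over all provers. The expression inside the norm is a vector in $\W_r\otimes\X_{r+1}$.

\begin{theorem}\label{thm:main}
Given a chain $K$ with $r$ turns and description length $N$, and a positive integer $k$, one can compute a rational number $w$ with
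\[
\nu(K)^2\le w\le(1+1/k)\,\nu(K)^2 .
\]
The computation is performed by logarithmic-space uniform circuits of size polynomial in $N$ and $k$, and of depth polynomial in $r$, $k$ and $\log N$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:pspace} from Theorem~\ref{thm:main}]
Take $K_0=V_0\ket{0\cdots0}$, $K_j=V_j$ for $0<j<r$, and $K_r=\Pi V_r$. Then $\nu(K)^2=\omega(V,x)$. These matrices are computed in polynomial depth by multiplying the matrices of the gates. Since $r$, $k$ and $\log N$ are polynomial in $\abs{x}$, the whole computation has polynomial depth, and so it runs in polynomial space. To decide a problem with a relative gap, use $2k$ in place of $k$ and accept if $w\ge(1+1/k)s(x)$.
\end{proof}

A \emph{scaling} is a sequence $g=(g_1,\ldots,g_r)$ of invertible operators on $\V_1,\ldots,\V_r$. With $g_0=g_{r+1}=1$, define the scaled chain by
\[
K^g_j=g_{j+1}K_j\,g_j^{-1}.
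\]
The operator $g_j$ commutes with $U_j$, because they act on different tensor factors. Every prover therefore produces the same vector from $K^g$ as from $K$, and so
\begin{equation}\label{eq:upper}
\nu(K)=\nu(K^g)\le\prod_{j=0}^r\norm{K_j^g}.
\end{equation}

\section{Overview of the algorithm}\label{sec:overview}

The algorithm for Theorem~\ref{thm:main} has three steps.
\begin{enumerate}
\item Decide whether $\nu(K)=0$. If it is not, find a scaling for which the bound \eqref{eq:upper} is tight up to a factor $D^{O(r)}$. This step removes all dependence on the magnitudes of the entries.
\item Improve the scaling repeatedly. Each iteration either lowers the logarithm of a smoothed bound by an inverse polynomial in $r$, $k$ and $\log D$, or certifies that the bound is nearly tight.
\item Take the best bound found, and round its appropriate root to a rational number.
\end{enumerate}
After the first step, the logarithm can fall by only $O(r\log D)$. This is what limits the number of iterations.

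\section{Preparing a well-scaled chain}\label{sec:prepare}

We begin with an approximate Cholesky factorization.

\begin{lemma}\label{lem:cholesky}
Given a positive definite matrix $R$ and a positive integer $k$ in unary, one can compute in $\class{NC}$ an invertible matrix $g$ with $I\le gRg^*\le(1+1/k)I$.
\end{lemma}

\begin{proof}
Let $R_{[i]}$ be the leading $i\times i$ submatrix of $R$. Let row $i$ of $L$ be the last row of $R_{[i]}^{-1}$, padded with zeros. The first $i$ entries of row $i$ of $LR$ are then $0,\ldots,0,1$. Hence $LRL^*$ vanishes below the diagonal. Being Hermitian, it is diagonal, with entries $d_i=(R_{[i]}^{-1})_{ii}>0$.

Multiply row $i$ of $L$ by a rational $c_i$ with $1\le c_i^2d_i\le1+1/k$. To find $c_i$, test in parallel the numbers $a2^b$, where $3k\le a\le6k$ and $\abs{b}$ is polynomially bounded. Consecutive candidates have ratio at most $1+1/(3k)$, so one of them works.
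\end{proof}

Multiplying $K_j$ by a positive integer multiplies $\nu(K)$ by the same integer. We may therefore clear denominators and assume that all entries are Gaussian integers. Define positive maps from operators on $\V_j$ to operators on $\V_{j+1}$ by
\[
\Phi_j(R)=\tr_{\X_{j+1}}\bigl(K_j(I_{\Y_j}\otimes R)K_j^*\bigr),
\]
and put $m=\Phi_r(\cdots\Phi_1(\Phi_0(1))\cdots)$. This is a nonnegative integer.

\begin{lemma}\label{lem:prepare}
If $m=0$, then $\nu(K)=0$. Otherwise, one can compute a scaling $g$, in depth polynomial in $r$ and $\log N$, such that
\[
\frac{m}{D^r}\le\nu(K)^2\le\prod_{j=0}^r\norm{K^g_j}_2^2\le2(2D)^r m .
\]
\end{lemma}

\begin{proof}
Consider the prover who stores each question and answers with half of a fresh maximally entangled state. The squared norm that it achieves is $m/\prod_j\dim\Y_j$. This proves the first inequality, and \eqref{eq:upper} gives the second.

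For $\gamma>0$, put $R_0=1$, and define $R_{j+1}=\Phi_j(R_j)+\gamma I$ for $0\le j<r$. Lemma~\ref{lem:cholesky} gives $g_j$ with $I\le g_jR_jg_j^*\le2I$ for $1\le j\le r$. In particular, $g_j^{-1}g_j^{-*}\le R_j$, and this also holds for $j=0$. Therefore
\[
\norm{K_j^g}_2^2=\tr\bigl(g_{j+1}\Phi_j(g_j^{-1}g_j^{-*})g_{j+1}^*\bigr)
\le\tr\bigl(g_{j+1}\Phi_j(R_j)g_{j+1}^*\bigr).
\]
For $j<r$, the right side is at most $\tr(g_{j+1}R_{j+1}g_{j+1}^*)\le2D$.

For $j=r$, let $B=\max\{1,\norm{K_0}_2^2,\ldots,\norm{K_r}_2^2\}$. Every $R\ge0$ satisfies $\norm{\Phi_j(R)}\le B\norm{R}$. Expanding the recursion shows that the right side is
\[
\Phi_r(R_r)=m+\gamma\sum_{j=1}^r\Phi_r(\cdots\Phi_j(I)\cdots)\le m+\gamma rB^r .
\]
Thus $\nu(K)^2\le\prod_j\norm{K_j^g}_2^2\le(2D)^r(m+\gamma rB^r)$.

If $m=0$, letting $\gamma\to0$ shows that $\nu(K)=0$. If $m\ge1$, take $\gamma=1/(rB^r)$. The matrices $R_j$ then have entries of polynomial length, and they are computed in $r$ stages of matrix multiplication.
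\end{proof}

From now on we assume $m\ge1$ and replace $K$ by this scaled chain. We write $\nu=\nu(K)>0$ and $\ell=\lceil\log_2D\rceil$. Lemma~\ref{lem:prepare} gives $\prod_j\norm{K_j}_2^2\le2(2D^2)^r\nu^2$, and hence
\begin{equation}\label{eq:range}
\sum_{j=0}^r\ln\norm{K_j}_2\le\ln\nu+2(r+1)\ell .
\end{equation}

\section{Approximating the value}\label{sec:descent}

Fix a positive integer $q$. For any chain $K$ of nonzero operators, define
\[
F_j=\tr\bigl((K_j^*K_j)^q\bigr),\qquad
\rho_j=\frac{(K_j^*K_j)^q}{F_j},\qquad
\sigma_j=\frac{(K_jK_j^*)^q}{F_j}.
\]
The density operators $\rho_j$ and $\sigma_j$ are concentrated on the inputs that $K_j$ stretches most, and on the corresponding outputs. Our potential function is
\[
f(K)=\sum_{j=0}^r\ln\norm{K_j}_{2q}=\frac1{2q}\sum_{j=0}^r\ln F_j .
\]
By \eqref{eq:upper}, it is at least $\ln\nu$ under every scaling. For $1\le j\le r$, define the \emph{mismatch} on $\V_j$, and the total mismatch, by
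\[
G_j=\tr_{\X_j}(\sigma_{j-1})-\tr_{\Y_j}(\rho_j),\qquad
\Delta(K)=\sum_{j=1}^r\norm{G_j}_1 .
\]
The algorithm is given in Figure~\ref{fig:algorithm}.

\begin{figure}[t]
\noindent\hrulefill
\begin{enumerate}
\item Set
\[
\theta=\frac1{20k},\qquad q=\frac{(r+1)^2\ell}{\theta^2},\qquad \delta=\frac{\theta^2}{r+1}.
\]
Let $\eta$ be the largest integer power of 2 that is at most $\delta/(2000q(r+1))$, and set $T=\lfloor160(r+1)\ell/(\eta\delta)\rfloor+1$.
\item Set $g_j=I$ for $1\le j\le r$.
\item For $t=0,\ldots,T-1$:
\begin{enumerate}
\item For the chain $K^g$, compute $P_t=\prod_{j=0}^rF_j$ and the mismatches $G_1,\ldots,G_r$.
\item For each $j$, compute $S_j$ from $G_j$ by Lemma~\ref{lem:sign}, with $\tau=\delta/(2r)$.
\item For each $j$, replace $g_j$ by $(I-\eta S_j)g_j$.
\end{enumerate}
\item Let $P=\min_tP_t$. Output the least number $w=(m/D^r)(1+\theta)^i$, with $i$ a nonnegative integer, for which $w^q\ge P$.
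\end{enumerate}
\noindent\hrulefill
\caption{Algorithm to approximate $\nu^2$.}
\label{fig:algorithm}
\end{figure}

\subsection{Lemmas used in the analysis}

The first lemma shows that a small mismatch makes the bound \eqref{eq:upper} nearly tight.

\begin{lemma}\label{lem:round}
Every chain of nonzero operators satisfies
\[
\nu(K)\ge\Bigl(1-(r+1)\sqrt{\frac{\ell}{2q}}-\sqrt{r\Delta(K)}\Bigr)\prod_{j=0}^r\norm{K_j}.
\]
\end{lemma}

\begin{proof}
Dividing each $K_j$ by its norm does not change $\rho_j$ or $\sigma_j$, so assume that $\norm{K_j}=1$. Choose $\W_0=\C$. For $j\ge1$, choose $\W_j$ of dimension at least $D$ and at least $\dim(\W_{j-1}\otimes\X_j)$.

Fix $j$, and take a singular-value decomposition $K_j=\sum_is_iy_ix_i^*$ with $1=s_1\ge s_2\ge\cdots>0$. For $j=0$ there is a single term, and we take $x_1=1$. Put $p_i=s_i^{2q}/F_j$. With orthonormal vectors $e_i\in\W_j$, define
\[
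\phi_j=\sum_i\sqrt{p_i}\,e_i\otimes x_i,\qquad
\psi_j=\sum_i\sqrt{p_i}\,e_i\otimes y_i .
\]
These unit vectors purify $\rho_j$ and $\sigma_j$, and we may take $\phi_0=1$.

We have $F_j\ge1$, and $(1-s)^2\le\ln(1/s)$ for $0<s\le1$. Since there are at most $D$ singular values,
\begin{equation}\label{eq:verifier-step}
\norm{K_j\phi_j-\psi_j}^2=\sum_ip_i(1-s_i)^2
\le\sum_ip_i\ln\frac1{s_i}
\le\frac1{2q}\sum_ip_i\ln\frac1{p_i}\le\frac{\ell}{2q}.
\end{equation}

For $1\le j\le r$, the reduced states of $\psi_{j-1}$ and $\phi_j$ on $\V_j$ differ by $G_j$. By \eqref{eq:uhlmann}, there is an isometry $U_j:\W_{j-1}\otimes\X_j\to\W_j\otimes\Y_j$ with
\begin{equation}\label{eq:prover-step}
\norm{U_j\psi_{j-1}-\phi_j}\le\sqrt{\norm{G_j}_1}.
\end{equation}
These isometries form a prover. All the $K_j$ and $U_j$ are contractions, so the errors in \eqref{eq:verifier-step} and \eqref{eq:prover-step} at worst add:
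\[
\norm{K_rU_r\cdots K_1U_1K_0-\psi_r}
\le(r+1)\sqrt{\frac{\ell}{2q}}+\sum_{j=1}^r\sqrt{\norm{G_j}_1}.
\]
The last sum is at most $\sqrt{r\Delta(K)}$ by the Cauchy--Schwarz inequality. As $\psi_r$ is a unit vector, the lemma follows.
\end{proof}

The second lemma bounds the effect of one update. Its error term involves neither the dimension nor a condition number.

\begin{lemma}\label{lem:descent}
Let $S_1,\ldots,S_r$ be Hermitian operators on $\V_1,\ldots,\V_r$ with $\norm{S_j}\le1$. Let $0<\eta\le1/(20q)$, and put $h_j=I-\eta S_j$. Then
\[
f(K^h)\le f(K)-\eta\sum_{j=1}^r\ip{G_j}{S_j}+21q(r+1)\eta^2 .
\]
\end{lemma}

\begin{proof}
Write $h_j^2=I+\alpha_j$ and $h_j^{-2}=I+\beta_j$, with $\beta_0=\alpha_{r+1}=0$. For $\abs{x}\le1/20$ we have $\abs{(1-x)^{-2}-1-2x}\le4x^2$. Hence
\begin{equation}\label{eq:alphabeta}
\norm{\alpha_j+2\eta S_j}\le\eta^2,\qquad
\norm{\beta_j-2\eta S_j}\le4\eta^2,\qquad
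\norm{\alpha_j},\norm{\beta_j}\le3\eta .
\end{equation}
By cyclicity of the trace, the new value of $F_j$ is
\[
F_j'=\tr\Bigl(\bigl(K_j^*(I+\alpha_{j+1})K_j(I+\beta_j)\bigr)^q\Bigr).
\]
Expand this expression in the $2q$ perturbations. The term with no perturbation is $F_j$. The terms with exactly one perturbation sum to
\[
qF_j\bigl(\ip{\sigma_j}{\alpha_{j+1}}+\ip{\rho_j}{\beta_j}\bigr).
\]
By H\"older's inequality, a term with $i$ perturbations has absolute value at most $F_j(3\eta)^i$. Since $6q\eta\le1$, the terms with $i\ge2$ contribute at most
\[
F_j\bigl((1+3\eta)^{2q}-1-6q\eta\bigr)\le F_j(6q\eta)^2 .
\]
Using $\ln(1+x)\le x$, we obtain
\[
\frac1{2q}\ln\frac{F_j'}{F_j}\le
\frac12\ip{\sigma_j}{\alpha_{j+1}}+\frac12\ip{\rho_j}{\beta_j}+18q\eta^2 .
\]
Now sum over $j$. By \eqref{eq:alphabeta}, the two terms that involve $S_j$ satisfy
\[
\frac12\ip{\sigma_{j-1}}{\alpha_j}+\frac12\ip{\rho_j}{\beta_j}
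\le-\eta\ip{G_j}{S_j}+\frac52\eta^2 .
\]
The total second-order error is at most $\frac52r\eta^2+18q(r+1)\eta^2\le21q(r+1)\eta^2$.
\end{proof}

The best choice of $S_j$ would be the sign of $G_j$. The third lemma gives a substitute with short entries that is within a constant factor of it.

\begin{lemma}\label{lem:sign}
Let $G$ be a Hermitian matrix of dimension at most $D$ with $\norm{G}\le1$, and let $0<\tau<1$ be rational. One can compute in $\class{NC}$ a Hermitian matrix $S$ with
\[
\norm{S}\le1\qquad\text{and}\qquad\ip{G}{S}\ge\frac{\norm{G}_1-\tau}{20}.
\]
The real and imaginary parts of its entries are multiples of $2^{-b}$, where $b=\lceil\log_2(100D)\rceil$.
\end{lemma}

\begin{proof}
Let $L=\lceil\log_2(2D/\tau)\rceil$, and consider the odd rational function
\[
a(x)=\sum_{i=0}^L\frac{2^ix}{1+4^ix^2}.
\]
Each term has the sign of $x$. For $x\neq0$, its absolute value is at most $\min\{u,1/u\}$, where $u=2^i\abs{x}$. Summing two geometric series gives $\abs{a(x)}\le4$.

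If $2^{-L}\le\abs{x}\le1$, then some term has $1\le u<2$, and so $\abs{a(x)}\ge2/5$. The eigenvalues of $G$ below $2^{-L}$ in absolute value contribute at most $\tau/2$ to $\norm{G}_1$. Therefore
\[
\ip{G}{a(G)}\ge\frac25\Bigl(\norm{G}_1-\frac\tau2\Bigr).
\]

The matrix $a(G)$ is computed exactly with $L+1$ inversions. Obtain $S$ from $a(G)/5$ by rounding real and imaginary parts toward zero, to multiples of $2^{-b}$. The result is Hermitian, and the rounding error has spectral norm at most $\sqrt2D2^{-b}<1/50$. Thus $\norm{S}\le1$, and
\[
\ip{G}{S}\ge\frac2{25}\Bigl(\norm{G}_1-\frac\tau2\Bigr)-\frac{\norm{G}_1}{50}
\ge\frac{\norm{G}_1-\tau}{20}.\qedhere
\]
\end{proof}

Each $G_j$ is a difference of two density operators, so $\norm{G_j}\le1$ and the lemma applies.

\subsection{Analysis of the algorithm}

Let $f_t$ and $\Delta_t$ be the potential and the total mismatch of $K^g$ at the start of iteration $t$. Then $P_t=e^{2qf_t}$, and $f_t\ge\ln\nu$ for every $t$.

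Suppose that $\Delta_t>\delta$. Lemma~\ref{lem:sign} gives
\[
\sum_j\ip{G_j}{S_j}\ge\frac{\delta-r\tau}{20}=\frac{\delta}{40}.
\]
The choice of $\eta$ ensures that $21q(r+1)\eta\le\delta/80$. Lemma~\ref{lem:descent} therefore gives $f_{t+1}\le f_t-\eta\delta/80$.

If this happened in all $T$ iterations, the potential would fall by more than $2(r+1)\ell$. That is impossible, because \eqref{eq:range} gives $f_0\le\ln\nu+2(r+1)\ell$. Some iteration $t<T$ therefore has $\Delta_t\le\delta$.

In that iteration, both error terms in Lemma~\ref{lem:round} are at most $\theta$. Hence $\prod_j\norm{K^g_j}\le\nu/(1-2\theta)$. Since $\norm{K^g_j}_{2q}\le D^{1/(2q)}\norm{K^g_j}$, we obtain
\[
e^{2f_t}\le D^{(r+1)/q}\,\frac{\nu^2}{(1-2\theta)^2}
\le\frac{e^{\theta^2}}{(1-2\theta)^2}\,\nu^2\le(1+5\theta)\nu^2 .
\]
The last inequality holds for $0\le\theta\le1/20$, by convexity and a check of the endpoints. It follows that
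\[
\nu^2\le P^{1/q}\le(1+5\theta)\nu^2 .
\]
The first candidate in step 4 is $m/D^r\le\nu^2$, and consecutive candidates have ratio $1+\theta$. The output thus satisfies
\[
\nu^2\le w\le(1+\theta)(1+5\theta)\nu^2\le(1+1/k)\nu^2 .
\]
Finally, we divide $w$ by the square of the factor that was introduced when denominators were cleared.

\section{Precision and depth}\label{sec:precision}

The only rounding inside the loop is that of Lemma~\ref{lem:sign}, and the analysis has already accounted for it. Every other operation in the loop is exact. It remains to check that the numbers stay short.

We have $q=O(r^2k^2\ell)$ and $T=O(r^6k^6\ell^2)$. Only the matrices $g_j$ are needed from one iteration to start the next. After $t$ iterations, $g_j$ is a product of $t$ matrices of norm at most 2, whose entries have denominator dividing $2^b/\eta$. Its entries therefore have $O(t(b+\log(1/\eta)))$ bits. In particular, their length grows only additively.

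Each iteration computes $K^g$ afresh from the $g_j$ and the fixed chain of Section~\ref{sec:prepare}. It then performs a constant number of parallel stages of inversion, powering, multiplication, addition and rounding. All the numbers involved have length polynomial in $N$ and $k$. One iteration thus has size polynomial in $N$ and $k$, and depth polynomial in $\log N$ and $\log k$.

By Lemma~\ref{lem:prepare}, only $O(rk\ell)$ candidates are needed in step 4, and they are tested in parallel. Composing the preparation, the $T$ iterations and this last step gives the bounds of Theorem~\ref{thm:main}.\qed

\section{Further consequences}\label{sec:further}

\begin{corollary}\label{cor:nc}
Each of the following quantities can be approximated to within a factor $1+1/k$, by uniform circuits of size polynomial in $N$ and $k$ and depth polynomial in $k$ and $\log N$. Here $N$ is the length of the input.
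\begin{enumerate}
\item For a positive semidefinite operator $Q$ on $\Y\otimes\X$, the value
\[
\mu(Q)=\max\{\ip{Q}{X}:X\ge0,\ \tr_\Y X=I_\X\}.
\]
\item The diamond norm $\norm{\Phi}_\diamond$ of a linear map $\Phi$ from operators on $\A$ to operators on $\B$.
\item For a real matrix $M$, the maximum $\beta(M)$ of $\sum_{s,t}M_{st}\ip{u_s}{v_t}$ over real unit vectors $u_s$ and $v_t$.
\end{enumerate}
\end{corollary}

\begin{proof}
In each case we give a chain with at most two turns, and apply Theorem~\ref{thm:main} with a constant multiple of $k$. Approximate square roots, where needed, are found by the search in Lemma~\ref{lem:cholesky}.

\emph{1.} Assume $Q\ne0$. Put $R=Q+\gamma I$, where $\gamma=\tr(Q)/(k\dim\X\dim\Y)$. The point $X=I/\dim\Y$ is feasible, so
\[
\mu(Q)\le\mu(R)=\mu(Q)+\gamma\dim\X\le(1+1/k)\mu(Q).
\]
Apply Lemma~\ref{lem:cholesky} to $R$, and set $K_1=g^{-*}$. Then $R/(1+1/k)\le K_1^*K_1\le R$. Let $K_0=\sum_i\ket{i}\ket{i}\in\X\otimes\X$. After the prover's turn, the reduced operator on $\Y\otimes\X$ is the Choi operator of the prover's channel. These operators are exactly the feasible points $X$, so $\nu(K)^2=\mu(K_1^*K_1)$.

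\emph{2.} Define $A_{ab},B_{ab}:\A\to\B$ by $A_{ab}\ket{a'}=\Phi(\ket{a'}\bra{a})\ket{b}$ and $B_{ab}=\ket{b}\bra{a}$. Put $A=\sum_{a,b}A_{ab}\otimes\ket{a,b}$, and define $B$ likewise. Both map $\A$ to $\B\otimes\V$, and $\Phi(X)=\tr_\V(AXB^*)$.

Take $K_0=1$, $K_1=A$ and $K_2=B^*$, with $\X_1=\V_1=\C$, $\Y_1=\A$, $\X_2=\Y_2=\B$ and $\V_2=\V$. A prover chooses a unit vector $u\in\W_1\otimes\A$ and an isometry $U:\W_1\otimes\B\to\W_2\otimes\B$. The inner product of its output with a unit vector $v\in\W_2\otimes\A$ is
\[
\ip{v}{B^*UAu}=\tr\bigl(U\,(\mathrm{id}\otimes\Phi)(uv^*)\bigr).
\]
Maximizing over $U$ gives the trace norm of $(\mathrm{id}\otimes\Phi)(uv^*)$. Maximizing also over $u$ and $v$ gives $\nu(K)=\norm{\Phi}_\diamond$.

\emph{3.} Take
\[
K_0=\sum_s\ket{s,s},\qquad K_1=\sum_{s,t}M_{st}\ket{t,t}\bra{s,s},\qquad K_2=\sum_t\bra{t,t}.
\]
A prover's output is $\sum_{s,t}M_{st}C_tu_s$, where $u_s=\bra{s}U_1\ket{s}$ and $C_t=\bra{t}U_2\ket{t}$ have norm at most 1. Pairing the output with a unit vector $z$ and taking real parts shows that $\nu(K)\le\beta(M)$, with $v_t=C_t^*z$. Conversely, given optimal vectors, take $U_1\ket{s}=u_s\otimes\ket{s}$ and $U_2=\sum_tC_t\otimes\ket{t}\bra{t}$. Here each $C_t$ is a unitary that maps $v_t$ to a fixed unit vector $z$. This prover attains $\beta(M)$.
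\end{proof}

The first quantity is the semidefinite program of \cite{JUW09}. For a density operator $\rho$, it equals $2^{-H_{\min}(\Y|\X)_\rho}$ \cite{KRS09}. The third is the entangled bias of an XOR game \cite{CHTW04}.

Applying the corollary to exponentially large matrices gives two further polynomial-space algorithms. One estimates the conditional min-entropy of the output of a quantum circuit to inverse-polynomial additive error. The other estimates the diamond distance between two quantum circuits to inverse-polynomial relative error, even when that distance is exponentially small.

\section{Conclusion}\label{sec:conclusion}

Polynomial space suffices to evaluate a quantum interactive proof system to inverse-polynomial relative error at every scale. Together with \cite{Liu26}, this shows that any problem having a proof system with a relative gap also has a two-message proof system with bounded error, although no black-box conversion exists.

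Our iteration bound $O(r^6k^6\log^2D)$ has not been optimized, and it would be interesting to know the true dependence on $k$ and $\log D$. The method also relies on there being a single prover, whose actions commute with a change of basis on the verifier's memory. Which other semidefinite programs have enough symmetry to be approximated in this way?

\begin{thebibliography}{PVWC07}

\bibitem[ALO16]{ALO16}
Z.~Allen-Zhu, Y.~T. Lee, and L.~Orecchia. Using optimization to obtain a width-independent, parallel, simpler, and faster positive SDP solver. In \emph{SODA}, 2016.

\bibitem[BBBV97]{BBBV97}
C.~Bennett, E.~Bernstein, G.~Brassard, and U.~Vazirani. Strengths and weaknesses of quantum computing. \emph{SIAM Journal on Computing}, 26(5), 1997.

\bibitem[BCP83]{BCP83}
A.~Borodin, S.~Cook, and N.~Pippenger. Parallel computation for well-endowed rings and space-bounded probabilistic machines. \emph{Information and Control}, 58, 1983.

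\bibitem[BFG+19]{BFG19}
P.~B\"urgisser, C.~Franks, A.~Garg, R.~Oliveira, M.~Walter, and A.~Wigderson. Towards a theory of non-commutative optimization: geodesic first and second order methods for moment maps and polytopes. In \emph{FOCS}, 2019.

\bibitem[Bha97]{Bha97}
R.~Bhatia. \emph{Matrix Analysis}. Springer, 1997.

\bibitem[Bor77]{Bor77}
A.~Borodin. On relating time and space to size and depth. \emph{SIAM Journal on Computing}, 6, 1977.

\bibitem[CHTW04]{CHTW04}
R.~Cleve, P.~H{\o}yer, B.~Toner, and J.~Watrous. Consequences and limits of nonlocal strategies. In \emph{CCC}, 2004.

\bibitem[CS87]{CS87}
E.~Christensen and A.~Sinclair. Representations of completely bounded multilinear operators. \emph{Journal of Functional Analysis}, 72, 1987.

\bibitem[Csa76]{Csa76}
L.~Csanky. Fast parallel matrix inversion algorithms. \emph{SIAM Journal on Computing}, 5(4), 1976.

\bibitem[FvdG99]{FvdG99}
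C.~Fuchs and J.~van~de Graaf. Cryptographic distinguishability measures for quantum-mechanical states. \emph{IEEE Transactions on Information Theory}, 45(4), 1999.

\bibitem[Gat93]{Gat93}
J.~von~zur Gathen. Parallel linear algebra. In \emph{Synthesis of Parallel Algorithms}, chapter 13. Morgan Kaufmann, 1993.

\bibitem[GGOW20]{GGOW20}
A.~Garg, L.~Gurvits, R.~Oliveira, and A.~Wigderson. Operator scaling: theory and applications. \emph{Foundations of Computational Mathematics}, 20, 2020.

\bibitem[Gur04]{Gur04}
L.~Gurvits. Classical complexity and quantum entanglement. \emph{Journal of Computer and System Sciences}, 69(3), 2004.

\bibitem[GW07]{GW07}
G.~Gutoski and J.~Watrous. Toward a general theory of quantum games. In \emph{STOC}, 2007.

\bibitem[GW13]{GW13}
G.~Gutoski and X.~Wu. Parallel approximation of min-max problems. \emph{Computational Complexity}, 22(2), 2013.

\bibitem[IKW12]{IKW12}
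T.~Ito, H.~Kobayashi, and J.~Watrous. Quantum interactive proofs with weak error bounds. In \emph{ITCS}, 2012.

\bibitem[JJUW11]{JJUW11}
R.~Jain, Z.~Ji, S.~Upadhyay, and J.~Watrous. QIP = PSPACE. \emph{Journal of the ACM}, 58(6), 2011.

\bibitem[JLL+20]{JLL20}
A.~Jambulapati, Y.~T. Lee, J.~Li, S.~Padmanabhan, and K.~Tian. Positive semidefinite programming: mixed, parallel, and width-independent. In \emph{STOC}, 2020. See the authors' notice in arXiv:2002.04830.

\bibitem[JUW09]{JUW09}
R.~Jain, S.~Upadhyay, and J.~Watrous. Two-message quantum interactive proofs are in PSPACE. In \emph{FOCS}, 2009. arXiv:0905.1300.

\bibitem[JY11]{JY11}
R.~Jain and P.~Yao. A parallel approximation algorithm for positive semidefinite programming. In \emph{FOCS}, 2011.

\bibitem[Kit97]{Kit97}
A.~Kitaev. Quantum computations: algorithms and error correction. \emph{Russian Mathematical Surveys}, 52(6), 1997.

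\bibitem[KLOS14]{KLOS14}
J.~Kelner, Y.~T. Lee, L.~Orecchia, and A.~Sidford. An almost-linear-time algorithm for approximate max flow in undirected graphs, and its multicommodity generalizations. In \emph{SODA}, 2014.

\bibitem[KRS09]{KRS09}
R.~K\"onig, R.~Renner, and C.~Schaffner. The operational meaning of min- and max-entropy. \emph{IEEE Transactions on Information Theory}, 55(9), 2009.

\bibitem[KW00]{KW00}
A.~Kitaev and J.~Watrous. Parallelization, amplification, and exponential time simulation of quantum interactive proof systems. In \emph{STOC}, 2000.

\bibitem[LFKN92]{LFKN92}
C.~Lund, L.~Fortnow, H.~Karloff, and N.~Nisan. Algebraic methods for interactive proof systems. \emph{Journal of the ACM}, 39(4), 1992.

\bibitem[Liu26]{Liu26}
Y.~Liu. Two messages suffice for quantum interactive proof systems. arXiv:2611.31236, 2026.

\bibitem[LN93]{LN93}
M.~Luby and N.~Nisan. A parallel approximation algorithm for positive linear programming. In \emph{STOC}, 1993.

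\bibitem[New64]{New64}
D.~J. Newman. Rational approximation to $\abs{x}$. \emph{Michigan Mathematical Journal}, 11, 1964.

\bibitem[Ovs26]{Ovs26}
M.~Ovsiankin. Computation and applications of Euclidean and normed representations of massive data. arXiv:2609.06329, 2026. Section 5.5.2.

\bibitem[PTZ16]{PTZ16}
R.~Peng, K.~Tangwongsan, and P.~Zhang. Faster and simpler width-independent parallel algorithms for positive semidefinite programming. arXiv:1201.5135.

\bibitem[PVWC07]{PVWC07}
D.~P\'erez-Garc\'{\i}a, F.~Verstraete, M.~Wolf, and J.~I. Cirac. Matrix product state representations. \emph{Quantum Information and Computation}, 7, 2007.

\bibitem[Sha92]{Sha92}
A.~Shamir. IP = PSPACE. \emph{Journal of the ACM}, 39(4), 1992.

\bibitem[She13]{She13}
J.~Sherman. Nearly maximum flows in nearly linear time. In \emph{FOCS}, 2013.

\bibitem[Uhl76]{Uhl76}
A.~Uhlmann. The ``transition probability'' in the state space of a $*$-algebra. \emph{Reports on Mathematical Physics}, 9(2), 1976.

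\bibitem[Wat09]{Wat09}
J.~Watrous. Semidefinite programs for completely bounded norms. \emph{Theory of Computing}, 5, 2009.

\bibitem[Wu10]{Wu10}
X.~Wu. Equilibrium value method for the proof of QIP = PSPACE. arXiv:1004.0264, 2010.

\end{thebibliography}

\end{document}
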